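# Classicality and companion forms at all slopes, without patching

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $x$ be a point on the eigenvariety of a definite unitary group of any rank. Assume that its Galois representation is irreducible, with regular integral weights and a regular refinement. We prove that its eigensystem is classical if and only if it is de Rham. We also determine all companion points, prove Breuil's locally analytic socle conjecture at $x$, and compute the number of non-classical eigenforms in a classical eigensystem. There is no restriction on the prime, the tame level or the residual representation, beyond the group being split at $p$. These results follow from one structure theorem for overconvergent forms near $x$.

## 1. Introduction

Control theorems of Coleman type, such as Johansson's [Jo] and the later results of [BPS] and [BP], say that overconvergent forms of small slope are classical. At larger slopes, classicality should be governed by the Galois representation. We prove an exact statement of this kind.

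### Setting

Let $F/F^+$ be a CM extension in which all places above $p$ split, and let $G/F^+$ be a totally definite unitary group in $n$ variables. Identify $G_p=G(F^+\otimes\mathbb Q_p)$ with $\prod_{v\mid p}\mathrm{GL}_n(F_v)$, with upper triangular Borel $B=TN$. Fix any tame level $U^p$ and a large finite extension $E/\mathbb Q_p$. Put
$$Y=G(F^+)\backslash G(\mathbb A^\infty)/U^p,\qquad \Pi=C^0(Y,E),\qquad \Sigma=\coprod_{v\mid p}\mathrm{Hom}(F_v,E),\qquad W=S_n^\Sigma .$$
Let $\mathbb T$ be the completed unramified Hecke algebra of $\Pi$, with rigid generic fibre $\mathcal X$. The eigenvariety $\mathcal E\subset\mathcal X\times\widehat T$ is the support of the dual of Emerton's Jacquet module $J_B(\Pi^{\rm la})$.

As in [BHS2], we write points as $(\rho,\delta)$. Here $\rho$ is an $n$-dimensional representation of $G_F$, and $T$ acts through $\iota(\delta)=\delta_B\cdot(\delta_{v,i}\varepsilon^{i-1})_{v,i}$. The cyclotomic character $\varepsilon$ has weight $1$.

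Fix $x=(\rho,\delta)\in\mathcal E(E)$ satisfying the following.

* **(H1)** $\rho$ is absolutely irreducible.
* **(H2)** For each $\sigma\in\Sigma$, the $\sigma$-weights of $\delta$ are distinct integers. Write them as $h_{\sigma,1}<\dots<h_{\sigma,n}$.
* **(H3)** $\delta_{v,i}/\delta_{v,k}$ is not an algebraic character for $i\ne k$.

For semistable $\rho$, (H2) and (H3) say that the Hodge–Tate weights are distinct and the Frobenius eigenvalues are distinct.

For $w\in W$, let $\delta_w$ be the algebraic twist of $\delta$ with weights $h_{\sigma,w_\sigma(i)}$, and put $x_w=(\rho,\delta_w)$. The longest element $w_0$ gives the dominant weight. Let $S^\dagger_w\subset J_B(\Pi^{\rm la})$ be the $x_w$-eigenspace. Let $S^{\rm cl}\subset S^\dagger_{w_0}$ be its classical, that is locally algebraic, subspace.

Let $X$ be the product over $\Sigma$ of the schemes of triples $(\nu,\mathcal F,\mathcal H)$, where $\mathcal F,\mathcal H$ are complete flags and $\nu\in\mathfrak{gl}_n$ preserves both. Its irreducible components $X_w$ are indexed by $W$. Fontaine's module $D_{\rm pdR}(\rho)$ carries:

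* a nilpotent operator $\nu$, which vanishes exactly when $\rho$ is de Rham;
* the Hodge flag $\mathcal H$;
* a flag $\mathcal F$ coming from the triangulation determined by $\delta$.

After choosing bases we obtain a point $\xi\in X(E)$. Let $w_x\in W$ be the relative position of its two flags.

**Theorem A.** *Assume (H1)–(H3).*

1. *(Classicality.) $S^{\rm cl}\neq0$ if and only if $\rho$ is de Rham at all places above $p$.*
2. *(Companion points.) $x_w\in\mathcal E$ if and only if $w\ge w_x$ in the Bruhat order.*
3. *(Socle.) Suppose $\rho$ is de Rham. Let $\mathcal C_w$ be the Orlik–Strauch representation attached to the simple highest weight module and the smooth character defined by $x_w$. Then $\mathrm{Hom}_{G_p}(\mathcal C_w,\Pi^{\rm la}[\rho])\ne0$ if and only if $w\ge w_x$.*
4. *(Multiplicities.) Suppose $\rho$ is de Rham. Then for every $w$,*
$$\dim S^\dagger_w=\dim S^{\rm cl}\cdot\dim\big(\omega_{X_w}\otimes k(\xi)\big).$$
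*In particular, every form in $S^\dagger_{w_0}$ is classical if and only if $X_{w_0}$ is Gorenstein at $\xi$.*

For generic crystalline $\rho$ the $\mathcal C_w$ are irreducible, and (3) is Breuil's socle conjecture [Br] as considered in [BHS2].

The forms near $x$ define an exact functor $\mathcal M$ from a deformed block $\mathcal O$ of category O to modules over a local Hecke algebra $A$ (§3). It sends the Verma module $\Delta_w$ to the completed stalk at $x_w$ of the sheaf of overconvergent forms. It sends the finite-dimensional module $L_{w_0}$ to the dual of the classical generalized eigenspace. The ring $A$ is an algebra over $R=\mathcal O_{X,\xi}$ (§4). Let $P\in\mathcal O$ be the antidominant projective, and let $\nabla_w$ be the dual Verma module.

**Theorem B.** *The module $Q=\mathcal M(P)$ has finite flat dimension over $R$. There is an explicit functor $\mathcal B:\mathcal O\to\mathrm{Coh}(X)$, independent of all global data, with*
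$$\mathcal M(M)\cong Q\otimes_R\mathcal B(M)_\xi\qquad\text{naturally in }M.$$
*Moreover, if $(\nu)$ denotes the ideal of matrix entries of $\nu$, then*
$$\mathcal M(\Delta_w)\cong Q\otimes\omega_{X_w},\qquad \mathcal M(\nabla_w)\cong Q\otimes\mathcal O_{X_w},\qquad \mathcal M(L_{w_0})\cong Q/(\nu)Q .$$

### Previous results

For $\mathrm{GL}_2/\mathbb Q$, classicality and companion forms go back to Kisin [Ki] and Breuil–Emerton [BE]. Pan [Pa2] and Jiang [Ji] prove classicality theorems for $\mathrm{GL}_2$ without a slope condition. In general rank, Chenevier [Ch2] treated non-critical points.

At critical points, the main result is due to Breuil, Hellmann and Schraen [BHS1, BHS2]. They prove (1)–(3) for crystalline $\rho$ whose Frobenius eigenvalue ratios avoid $1$ and $q_v$, under the Taylor–Wiles hypotheses:

* $p>2$;
* $F/F^+$ is unramified and $G$ is quasi-split at all finite places;
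* the level is hyperspecial at inert places;
* $\bar\rho(G_{F(\zeta_p)})$ is adequate.

Extensions by Ding [Di], Wu [Wu], Breuil–Ding [BD] and He [He] also use patching. Under the same kind of hypotheses, Hellmann, Hernandez and Schraen [HHS] prove the multiplicity formula and a patched form of Theorem B for $n=3$, with Bezrukavnikov's functor [Be] as $\mathcal B$. They state the case of general $n$ as an expectation; compare [EGH, Expectation 6.2.27].

Theorem A removes all the Taylor–Wiles hypotheses. For example, $p=2$ and reducible $\bar\rho$ are allowed. It also allows arbitrary monodromy, and (2) covers points that are not de Rham. To my knowledge, (4) and Theorem B are new for $n\ge4$ even under the Taylor–Wiles hypotheses. We do not treat infinite slope, or points violating (H1)–(H3).

### Method

We replace patching by flatness over weight space. The one new arithmetic input is a vanishing statement for $\nu$ along each root hyperplane (§5). It shows that $Q$ has finite flat dimension in codimension one. Near $\xi$, one can pass from $X$ to a smooth component by a chain of exact zero divisors. At each step the exactness we need says that two determinants are units, and this can be checked in codimension one (§6).

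## 2. Preliminaries

All constructions are products over $\sigma\in\Sigma$, and we usually omit $\sigma$. Put
$$S=E[[a_1,\dots,a_n]],\qquad C=S[b_1,\dots,b_n]/\big(f(a)-f(b):f\text{ symmetric}\big).$$
Let $\mathfrak m$ be the maximal ideal of $S$. The ring $C$ is reduced, Gorenstein and free over $S$. Its components are the quotients $S_w\cong S$ given by $b_{w(i)}=a_i$.

If $N$ is an $S$-torsion-free $C$-module and $\Omega\subset W$, let $N_\Omega$ be the submodule of elements supported on the components in $\Omega$. We often use the following determinant principle.

**(D)** A map of finite free $S$-modules that is an isomorphism at all primes of height at most one is an isomorphism.

### 2.1. The scheme $X$

Two flags have position $w$ if, in some basis, $\mathcal H_j=\langle e_1,\dots,e_j\rangle$ and $\mathcal F_i=\langle e_{w(1)},\dots,e_{w(i)}\rangle$. The locus $U_w\subset X$ of position $w$ is a vector bundle over the corresponding orbit of pairs of flags. Its closure is $X_w$. Let $a_i$ and $b_j$ be the eigenvalues of $\nu$ on $\mathcal F_i/\mathcal F_{i-1}$ and $\mathcal H_j/\mathcal H_{j-1}$.

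By [BHS2, §2], $X$ is reduced and equidimensional, the equations $\nu\mathcal F\subset\mathcal F$ present it as a local complete intersection, and the map $a$ is flat. By [BR], each $X_w$ is Cohen–Macaulay.

From now on we base change $X$ from $E[a]$ to $S$. It is then a $C$-scheme, and over $\mathrm{Frac}\,S$ it is the disjoint union of the $U_w$. Write $\mathcal G^\vee=\mathcal Hom(\mathcal G,\mathcal O_X)$, so that $\mathcal O_{X_w}^\vee$ is locally $\omega_{X_w}$. We abbreviate maximal Cohen–Macaulay to MCM.

### 2.2. Deformed category O

Let $\mathfrak g=\prod_\Sigma\mathfrak{gl}_{n,E}$. We have $\iota(\delta_w)=z^{\mu_w}\chi$, where $\mu_{w,i}=h_{w(i)}+i-1$ and the smooth character $\chi$ does not depend on $w$.

Let $\mathcal O$ be the block of the $S$-deformed category O, consisting of finitely generated modules, that contains the Verma modules $\Delta_w$ of highest weight $\mu_w+a$. Let $L_w$ be the simple quotient of $\Delta_w$, and let $P$ be the projective cover of $L_e$. The ring $C$ acts centrally on $\mathcal O$, and acts on $\Delta_w$ through $S_w$. We use the following results of Soergel [So]; see also [Fi].

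* **(O1)** $\mathcal O$ has enough projectives and finite global dimension. The wall-crossing functors $\Theta_s$ are exact, preserve projectives and kill $L_{w_0}$. Projectives have Verma flags and are summands of sums of modules $\Theta_{s_1}\cdots\Theta_{s_r}\Delta_{w_0}$.
* **(O2)** $P$ is self-dual, each $\Delta_w$ occurs once in its Verma flag, and $\mathrm{End}(P)=C$.
* **(O3)** The functor $\mathbb V=\mathrm{Hom}(P,-)$ to $C$-modules is fully faithful on projectives. Also $\mathbb V\Theta_s\cong C\otimes_{C^s}\mathbb V$, where $s$ permutes the $b_j$.

We record two consequences. If $\Omega$ is a lower set for the Bruhat order, ordering the Verma flag of $P$ and its dual shows that
$$P/P_{W\setminus\Omega}\ \text{ and }\ P/P_\Omega\ \text{ are $S$-flat.}\tag{2.1}$$
Since $\nabla_w$ has simple head $L_e$, it is a quotient of $P$. This and its dual give
$$\nabla_w\cong P/P_{W\setminus\{w\}},\qquad\Delta_w\cong P_{\{w\}},\tag{2.2}$$
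and $P/P_{\{w\}}$ is $S$-flat.

### 2.3. Finite flat dimension

**Lemma 2.1.** *Let $R'\to A'$ be a local map of noetherian local rings, with $R'$ Gorenstein of residue field $k$. Let $N$ be a finite $A'$-module with $\mathrm{Tor}^{R'}_i(N,k)=0$ for $i>d$. Then $N$ has finite flat dimension over $R'$. For every MCM $R'$-module $\mathcal G$,*
$$\mathrm{Tor}^{R'}_{>0}(N,\mathcal G)=0,\qquad N\otimes\mathcal G\cong\mathrm{Hom}_{R'}(\mathcal G^\vee,N),$$
*and $N\otimes\mathcal G$ has a right resolution by finite sums of copies of $N$. In particular, if $R'$ is an $S$-algebra and $N$ is finite free over $S$, then so is $N\otimes\mathcal G$.*

*Proof.* We show that $\mathrm{Tor}_i(N,R'/\mathfrak p)=0$ for $i>d$, by induction on $\dim R'/\mathfrak p$. If $\mathfrak p$ is not maximal, choose a non-unit $f\notin\mathfrak p$. Then $\mathrm{Tor}_i(N,R'/\mathfrak p)/f$ embeds in $\mathrm{Tor}_i(N,R'/(\mathfrak p,f))=0$. Apply Nakayama's lemma over $A'$.

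An MCM module is a syzygy in a doubly infinite exact complex of finite free modules whose dual is exact. As $N$ has finite flat dimension, the complex stays exact after tensoring with $N$. The assertions follow, the last because $S$ is regular. ∎

## 3. Overconvergent forms as a functor

This construction follows [BHS2, §5.2] and [HHS]. Let $M\in\mathcal O$ have finite length. Let $B$ act on $M$, with $N$ acting by exponentiation and $T$ acting by $z^\mu$ on the weight space $\mu+a$. Let $T_0,N_0$ be the integral points of $T,N$. The contracting monoid $T^+$ acts by Hecke operators on
$$\mathsf H(M)=\mathrm{Hom}_{\mathfrak g}(M,\Pi^{\rm la})^{N_0}.$$
Let $\Phi(M)$ be the generalized $(\rho,\chi)$-eigenspace for $\mathbb T\times T^+$.

For $d\ge0$, let $\widehat U_d$ be the $p$-adic completion of $U(p^d\mathfrak g_{\mathcal O_E})$, with $p$ inverted. It is flat over $U(\mathfrak g)$, because the ring being completed is noetherian.

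**Lemma 3.1.** *$\Phi$ is exact and has finite-dimensional values.*

*Proof.* Small open subgroups of $G_p$ act freely on $Y$. So $\mathrm{Hom}_{\mathfrak g}(M,\Pi^{\rm la})$ is the space of sections of a sheaf on the profinite set $Y$, with stalks $\varinjlim_d(\widehat U_d\otimes_{U(\mathfrak g)}M)^*$. It is exact in $M$ by flatness and Hahn–Banach. The group $N_0$ acts on it smoothly, and $T_0$ acts locally finitely. Hence the generalized $\chi|_{T_0}$-eigenspace $\mathsf H_\chi(M)\subset\mathsf H(M)$ is exact in $M$.

Fix a strictly contracting $t\in T^+$. Say that $M$ is good if $\mathsf H_\chi(M)$ is the direct sum of a finite-dimensional space where $U_t-\chi(t)$ is nilpotent and a space where it is bijective.

For $M=\Delta_w/\mathfrak m$, the space $\mathsf H_\chi(M)$ is the usual space of overconvergent forms of a fixed weight. On it $U_t$ is compact at each radius and improves the radius, so $M$ is good. Goodness is stable under kernels, cokernels and extensions. By induction on $w$, every $L_w$ is good, and hence so is every $M$. Taking generalized eigenspaces is exact on good objects. ∎

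For $M\in\mathcal O$ put $\mathcal M(M)=\varprojlim_k\Phi(M/\mathfrak m^kM)^*$. By Artin–Rees, this is an exact $S$-linear functor to finite $S$-modules. It commutes with $\mathrm{Tor}^S(-,E)$, so
$$\mathcal M\text{ sends $S$-flat objects to free $S$-modules.}\tag{3.1}$$

By the universal property of Verma modules, $\mathcal M(\Delta_w)$ is the completed stalk at $x_w$ of the dual of $J_B(\Pi^{\rm la})$. It is a faithful module over $A_w=\widehat{\mathcal O}_{\mathcal E,x_w}$, where $A_w=0$ if $x_w\notin\mathcal E$. The element $a_i$ acts as $\mathrm{wt}(\delta_i)-h_{w(i)}$.

Let $A$ be the image of $\widehat{\mathcal O}_{\mathcal X\times\widehat T,(\rho,\chi)}$ in $\prod_wA_w$, where the $w$-th map twists by $z^{\mu_w}$. It is a finite local $S$-algebra. It acts on $\mathcal M(M)$ for projective $M$, because that module is $S$-free and is generically a sum of modules $\mathcal M(\Delta_w)$. Hence it acts on every $\mathcal M(M)$. By construction,
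$$(S_w^\dagger)^*=\mathcal M(\Delta_w)/\mathfrak m_A,\qquad (S^{\rm cl})^*=\mathcal M(L_{w_0})/\mathfrak m_A .\tag{3.2}$$
Breuil's adjunction formula ([Br, Théorème 4.3], [BHS2, §5.2]) gives
$$\mathrm{Hom}_{G_p}(\mathcal C_w,\Pi^{\rm la}[\rho])^*=\mathcal M(L_w)/\mathfrak m_A.\tag{3.3}$$
Since $x\in\mathcal E$, some $\mathcal M(\Delta_w)$ is nonzero. So $Q\ne0$ by (O2).

## 4. The map from $\mathrm{Spec}\,A$ to $X$

We use two standard facts.

* **(E1)** A classical eigensystem of highest weight $\mu$ has a Galois representation that is de Rham with weights $\mu_i-i+1$ and satisfies local-global compatibility at $p$ up to semisimplification. This follows from base change and [Ca].
* **(E2)** $\mathcal E$ is reduced. A point of locally algebraic weight has arbitrarily small affinoid neighbourhoods in which the classical points with all gaps $\mu_i-\mu_{i+1}$ above any given bound are Zariski dense ([Ch1, §3]; see also [BD, §3.2]).

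By (H1), the pseudocharacter comes from a representation $\rho_A$ over $A$, and from a representation over a neighbourhood of each $x_w$.

Take a classical point $y$ as in (E2), near $x_w$ and with large gaps. The valuations of the $\delta_{y,i}$ at a uniformizer are those at $x_w$. So the smooth parts of the $\delta_{y,i}$ have widely separated valuations, and $\rho_y$ is crystabelline. It has a triangulation whose parameter is $\delta_y$ up to a permutation of the weights. A nontrivial permutation would give a submodule of negative slope, contradicting étaleness. Hence $\rho_y$ is strictly trianguline with parameter $\delta_y$.

By [KPX, Corollary 6.3.10], after a proper birational modification of the neighbourhood and after inverting $t$, the family of $(\varphi,\Gamma)$-modules has a triangulation with the universal parameter, up to line bundles.

Inverting $t$ makes algebraic twists invisible. So the universal parameters on the various $A_w$ come from one parameter $\delta_A$ over $A$. The next lemma uses a descent argument of Bellaïche–Chenevier [BC, Chapter 3].

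**Lemma 4.1.** *For each $v\mid p$ and each artinian quotient $\Lambda$ of $A$, the module $\mathcal D=D_{\rm rig}(\rho_\Lambda|_{G_{F_v}})[1/t]$ has a unique triangulation with parameter $\delta_\Lambda$.*

*Proof.* For a character $\eta$ with values in $E$, the space $H^0(\mathcal R(\eta)[1/t])$ has dimension one if $\eta$ is algebraic, and is zero otherwise [KPX, §6.2]. With (H3), this gives uniqueness.

Consider the maps from $A$ to the artinian quotients of the local rings of the modifications, at points above the $x_w$. Their kernels have zero intersection, by reducedness and the theorem on formal functions. By Chevalley's lemma, finite intersections of these kernels are cofinal among open ideals. So we may assume that $\Lambda$ embeds in a finite $E$-algebra $\Lambda'$ over which the triangulation exists.

For a finite $\Lambda$-module $K$, put $\mathsf h(K)=H^0(\mathcal D(\delta_{\Lambda,1}^{-1})\otimes_\Lambda K)$. This functor is left exact, and $\dim\mathsf h(E)=1$ by (H3). Hence $\dim\mathsf h(K)\le\dim K$. Equality holds for $\Lambda'$, and therefore for its submodule $\Lambda$. Thus $\mathsf h(\Lambda)\ne\mathsf h(\mathfrak m_\Lambda)$, and some element of $\mathsf h(\Lambda)$ has nonzero reduction.

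Over $\Lambda'$ this element generates the first step of the triangulation. So it spans a direct summand modulo $\mathfrak m_\Lambda$, and hence over $\Lambda$. Pass to the quotient and repeat. ∎

Now apply Fontaine's functor $D_{\rm pdR}$ with artinian coefficients ([Fo], [BHS2, §§3.1–3.3]) and pass to the limit. For each $\sigma$ we obtain a free $A$-module $D$ of rank $n$, an operator $\nu$, and two $\nu$-stable flags of direct summands:

* $\mathcal F$, from Lemma 4.1, on whose graded pieces $\nu$ acts by the $a_i$;
* $\mathcal H_j=\mathrm{Fil}^{-h_j}D$, on whose graded pieces $\nu$ acts by elements $b_j\in\mathfrak m_A$.

We normalize the sign of $\nu$ so that the Sen weights of $\rho_A$ are $h_j+b_j$. If $(e_j)$ is a basis adapted to $\mathcal H$, then over each artinian quotient
$$D^+_{\rm dif}\text{ has basis }t^{h_j}e_j,\text{ with connection }\partial=t\tfrac d{dt}+\nu.\tag{4.1}$$

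Choosing bases gives a local map $R\to A$. Comparing Sen weights gives $b_{w(i)}=a_i$ in $A_w$. So the action of $C$ on $\mathcal M$ through $R$ agrees with its action through $\mathcal O$.

## 5. The Fontaine operator along a wall

Fix $\sigma$, a root $\alpha=(i,k)$ with $i<k$, and $w\in W$ with $l=w(i)>j=w(k)$. Put
$$\tau=a_i-a_k,\qquad m=h_l-h_j,\qquad L_w^\alpha=\mathrm{im}\big(\Delta_w\to\nabla_w/\tau\big),$$
using the canonical map.

For a family of representations of $G_{F_v}$, consider the condition
$$1\wedge\partial\wedge\dots\wedge\partial^{\,n(m+1)-1}=0\quad\text{in}\quad\textstyle\bigwedge^{n(m+1)}\mathrm{End}\big(D^+_{{\rm dif},\sigma}/t^{m+1}\big).\tag{$*$}$$
It is cut out by an ideal of the base, compatibly with base change. It is unchanged if the representation is replaced by a sum of copies of itself. Let $I\subset\widehat{\mathcal O}_{\mathcal X,\rho}$ be this ideal.

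For a root $\beta=(i',k')$ at $\sigma$, put $\ell_\beta(\mu)=\mu_{i'}-\mu_{k'}+k'-i'$. Thus $\ell_\alpha(\mu_w+a)=m+\tau$. Call a dominant integral weight, or a classical point of that weight, *special* if $\ell_\beta(\mu)=m$ for some simple root $\beta$ at $\sigma$. At a special point, (E1) shows that $\partial$ is semisimple with a repeated eigenvalue, so $(*)$ holds.

**Proposition 5.1.** *The ideal $I$ annihilates $\mathcal M(L_w^\alpha)$.*

When $\alpha$ is not simple, dominant weights are not Zariski dense in the hyperplane $\ell_\alpha=m$. We therefore use special points of all slopes in $\Pi$, in the spirit of [DPS].

*Proof.* **Step 1: annihilators.** Let $J\subset\widehat U_d$ be the common annihilator of the algebraic representations $V_\mu$ with $\mu$ special. It is a closed two-sided ideal and contains the weight components of its elements.

The Harish-Chandra projection $\mathrm{hc}$ maps the weight zero part of $\widehat U_d$ to functions on the polydisc $\mathbb D=\{|\mu_i|\le|p|^{-d}\}$. Let $Z\subset\mathbb D$ be the zero set of $\mathrm{hc}(J_0)$, where $J_0$ is the weight zero part of $J$. We claim that $Z$ contains $H_\gamma=\{\ell_\gamma=m\}$ for every positive root $\gamma$ at $\sigma$. For simple $\gamma$ this follows from the density of special weights. For the others we use an analytic form of a standard argument about primitive ideals.

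Let $\beta$ be simple, with root vectors $e,f$. For $u\in U(\mathfrak g)$ of weight zero, define a polynomial $F_u$ by
$$u f^rv_\mu=F_u(\mu,r)f^rv_\mu$$
in the Verma module of highest weight $\mu$. If $u$ is a PBW monomial of degree $g$, then $F_u$ has integer coefficients and degree at most $g$. So $u\mapsto F_u$ extends continuously to the weight zero part of $\widehat U_d$, with values in functions on $\mathbb D\times\{|r|\le|p|^{-d}\}$. We have
$$\mathrm{hc}(e^ruf^r)(\mu)=F_u(\mu,r)\,r!\prod_{g=1}^r(\ell_\beta(\mu)-g),\qquad F_u(\mu,\ell_\beta(\mu))=\mathrm{hc}(u)(s_\beta\cdot\mu).$$
The second identity holds when $\ell_\beta(\mu)$ is a positive integer, since $f^{\ell_\beta(\mu)}v_\mu$ is then a highest weight vector. It follows in general by density and continuity.

Suppose $\mu\in Z$ and $\ell_\beta(\mu)\notin\mathbb Z$. For $u\in J_0$, the first identity shows that $F_u(\mu,\cdot)$ vanishes on $\mathbb N$, hence identically. The second then gives $s_\beta\cdot\mu\in Z$. By density, $H_\gamma\subset Z$ implies $H_{s_\beta\gamma}\subset Z$ whenever $\gamma\ne\beta$. This proves the claim.

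Let $v$ be the highest weight vector of $\Delta_w$, and let $u\in J$ be a weight vector. Then $uv\in\Delta_w$ is defined, by Taylor expansion of the Cartan factors of $u$ at $\mu_w$. For $e'\in U(\mathfrak n)$ of the opposite weight,
$$e'uv=\mathrm{hc}(e'u)(\mu_w+a)\,v .$$
This is divisible by $\tau$, because $H_\alpha\subset Z$. So $uv$ maps to zero in $L_w^\alpha$.

**Step 2: Hecke operators.** For large $r$, let $K_r\subset G_p$ be the principal congruence subgroup of level $p^r$. Let $\Pi_r$ be the Banach space of functions that are rigid analytic on each $K_r$-orbit of $Y$.

Hecke operators act on $\Pi_r$ by matrices over $\mathcal O_E[K_r]$, and $K_{r+g}$ acts trivially on the unit ball modulo $p^g$. So $\mathbb T$ acts continuously for the operator norm, and an open ideal acts with norm at most $|p|$. (This observation is Pan's [Pa1].) The action therefore extends to $\mathcal O(\mathcal U)$ for a large affinoid $\mathcal U\subset\mathcal X$ containing $\rho$.

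An element of $\Phi(L_w^\alpha/\mathfrak m^g)$ is determined by its value $\phi$ on $v$. Choose $r_0$ with $\phi\in\Pi_{r_0}$. Then choose $d\geq r_0$ such that $\widehat U_d$ acts on $\Pi_{r_0}$, and $r\ge d+2$. By Step 1, every weight vector of $J$ kills $\phi$. Here the limits involved take place in finite-dimensional weight spaces. Hence $J\phi=0$.

Let $f\in\mathcal O(\mathcal U)$ vanish at all special points of $\mathcal U$. For special $\mu$, consider the functions in $\Pi_r$ that are matrix coefficients of $V_\mu$ on every orbit. They are classical forms, on which $\mathbb T$ acts semisimply, so $f$ kills them.

Fix $y\in Y$. Expanding in exponential coordinates, we can write the bounded functional $\psi\mapsto(f\psi)(y)$ on $\Pi_r$ as
$$\psi\longmapsto\sum_{y'}(u_{y'}\psi)(y').$$
Here $y'$ runs through orbit representatives, and $u_{y'}$ is a differential operator of infinite order. It lies in $\widehat U_d$ because $r\ge d+2$. By the previous paragraph, $u_{y'}\in J$. Hence $f\phi=0$.

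So $\phi$ is killed by the ideal of $\mathcal Y$, the reduced Zariski closure of the special points in $\mathcal U$.

**Step 3: $I$ vanishes on $\mathcal Y$.** Let $\mathrm{Sp}\,\Lambda$ be an irreducible component of $\mathcal Y$ through $\rho$, with pseudocharacter $\mathrm{tr}$. Choose $g_1,\dots,g_{n^2}\in G_F$ such that the $\rho(g_i)$ are a basis of $M_n(E)$. Let $\mathcal V$ be the Zariski open set where $\det(\mathrm{tr}(g_ig_k))\ne0$. It contains $\rho$.

The module $\mathcal A=\Lambda[G_F]/\ker(\mathrm{tr})$ embeds in $\Lambda^{n^2}$ by $g\mapsto(\mathrm{tr}(gg_i))_i$. So it is finite, with a continuous $G_F$-action. Over $\mathcal V$ it is free, and it is locally the sum of $n$ copies of the associated representation, after a finite extension of scalars.

Choose a blow-up of $\mathrm{Sp}\,\Lambda$ that is an isomorphism over $\mathcal V$ and on which $\mathcal A$ modulo torsion becomes locally free. The locus $(*)$ on the blow-up is closed analytic. Its image is closed and contains the special points of $\mathcal V$, which are Zariski dense. So $(*)$ holds at every point of $\mathcal V$, and hence identically, as $\mathcal V$ is reduced.

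Thus $I$ maps to zero in $\widehat{\mathcal O}_{\mathcal Y,\rho}$, and $I\phi=0$. ∎

## 6. $Q$ has finite flat dimension

Call $(z,c)$ an *exact pair* on a module $N$ if $\ker z=cN$ and $\ker c=zN$.

**Proposition 6.1.** *Let $\mathfrak q$ be a prime of $A$ above a prime $\mathfrak p\subset S$ of height at most one, and let $\mathfrak r$ be its preimage in $R$. Then $Q_{\mathfrak q}$ has finite flat dimension over $R_{\mathfrak r}$.*

*Proof.* If $\mathfrak p$ contains no difference $a_i-a_k$, then $R_{\mathfrak r}$ is regular. Otherwise $\mathfrak p=(\tau)$, with $\tau=a_i-a_k$ and $i<k$. Let $j<l$ be the two indices with $b_j\equiv b_l\equiv a_i$ modulo $\mathfrak r$.

Near $\mathfrak r$, the generalized eigenspace $V=\ker\big((\nu-a_i)(\nu-a_k)\big)$ is a rank two summand, and both flags split along the eigenspace decomposition. So $X$ is locally smooth over the corresponding scheme for $\mathrm{GL}_2$, the two lines being $V\cap\mathcal F_i$ and $V\cap\mathcal H_j$. If these lines differ at $\mathfrak r$, then $R_{\mathfrak r}$ is regular.

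Otherwise choose a basis $e_j,e_l$ of $V$, with $e_j$ spanning $V\cap\mathcal H_j$. Write
$$\nu e_l=b_le_l+ye_j,\qquad V\cap\mathcal F_i=\langle e_j+ze_l\rangle .$$
Then $a_i=b_j+yz$, and the local equation of $X$ is
$$zc=0,\qquad c=b_l-a_i=b_l-b_j-yz .$$
So $(z,c)$ is an exact pair on $R_{\mathfrak r}$, and $R_{\mathfrak r}/z$ is regular. It suffices to show that $(z,c)$ is an exact pair on $Q_{\mathfrak q}$. Indeed, $Q_{\mathfrak q}\otimes^LR_{\mathfrak r}/z$ is then a module over a regular ring, and Lemma 2.1 applies.

Two components pass through $\mathfrak r$.

* On $X_w$, where $w(i)=l$ and $w(k)=j$, we have $c=0$ and $\tau=yz$.
* On $X_{w'}$, where $w'=(j\,l)w$, we have $z=0$ and $c=-\tau$.

Localize $C$ and $P$ at $\mathfrak r\cap C$. Then $C$ becomes $S_{\mathfrak p}[c]/(c(c+\tau))$. By (2.2), $\ker(c|_P)=\Delta_w$, and $c$ induces a map $\nabla_{w'}\to\Delta_{w'}$. These two localized modules are simple modulo $\tau$, because $w'$ is antidominant for the only integral root. So the map is either an isomorphism or divisible by $\tau$. The latter would give $c\in\tau\,\mathrm{End}(P)$, contradicting (O2). Therefore $P/cP=\nabla_w$, and
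$$K:=\ker(c|_{Q_{\mathfrak q}})=\mathcal M(\Delta_w)_{\mathfrak q},\qquad K':=Q_{\mathfrak q}/c=\mathcal M(\nabla_w)_{\mathfrak q}.$$
Both modules are $S$-torsion-free, and the natural map $K\to K'$ is injective.

We next compute $IA_{\mathfrak q}$ from (4.1). Complete $e_j,e_l$ to an adapted basis by eigenvectors of $\nu$. The diagonal entries of $\partial$ on $D^+_{\rm dif}/t^{m+1}$ are $h_r+b_r+g$, for $0\le g\le m$. They are distinct modulo $\mathfrak q$, except on the pair $t^{h_l}e_j,\ t^{h_l}e_l$. On that pair $\partial$ has matrix
$$\begin{pmatrix}h_l+b_j&y\\0&h_l+b_l\end{pmatrix}.$$
By the Chinese remainder theorem, $IA_{\mathfrak q}=(y,\,b_l-b_j)$.

The map $\Delta_w\to P\to\nabla_w$ is a multiple of the canonical map. So Proposition 5.1 gives
$$yK\subset\tau K'=yzK'.$$
Both $y$ and $z$ are injective on $K'$, since their product is $\tau$. Hence $K\subset zK'$. It follows that multiplication by $z$ is a bijection $Q_{\mathfrak q}/c\to\ker(c|_{Q_{\mathfrak q}})$. This says that $(z,c)$ is an exact pair. ∎

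**Theorem 6.2.** *$Q$ has finite flat dimension over $R$.*

*Proof.* **A chain of subschemes.** Put $w=w_x$. Near $\xi$, choose a basis $(e_j)$ adapted to $\mathcal H$ such that $\mathcal F_i=\langle e_{w(1)},\dots,e_{w(i)}\rangle$ at $\xi$. Nearby flags $\mathcal F$ have unique adapted bases
$$f_i=e_{w(i)}+\sum_{k>i}z_{ki}e_{w(k)}.$$
On the smooth variety where $\nu$ is only required to preserve $\mathcal H$, write
$$\nu f_i\equiv a_if_i+\sum_{k>i}g_{ki}e_{w(k)}\pmod{\mathcal F_{i-1}}.$$
The $g_{ki}$ form a regular sequence defining $X$.

List the $z_{ki}$ with $w(k)>w(i)$ as $z_1,\dots,z_d$, in order of increasing $i$ and, for fixed $i$, decreasing $w(k)$. If there are several $\sigma$, treat them one after another. Put $R_r=R/(z_1,\dots,z_r)$. Then $R_d$ is the local ring of $U_w$, so it is regular.

Suppose $z_{r+1}=z_{ki}$, and put $j=w(k)$. Modulo $z_1,\dots,z_r$ we have $f_{i'}\in\mathcal H_{w(i')}$ for $i'<i$, and $f_i\in\mathcal H_j$. So $f_1,\dots,f_{i-1},e_{w(i)},\dots,e_{w(n)}$ is, after reordering, a basis adapted to $\mathcal H$. The image of $(\nu-a_i)f_i$ in $\mathcal H_j/\mathcal H_{j-1}$ then gives
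$$g_{ki}\equiv c_{r+1}z_{r+1}\pmod{z_1,\dots,z_r},\qquad c_{r+1}:=b_j-a_i .$$
Thus $R_{r+1}$ is obtained from $R_r$ by replacing the defining equation $c_{r+1}z_{r+1}$ by $z_{r+1}$. By induction, $R_r$ and $R_r/c_{r+1}$ are complete intersections of dimension $\dim R$, and $(z_{r+1},c_{r+1})$ is an exact pair on $R_r$.

The same adapted basis computes the position $u$ of a nearby pair of flags. If $f_{i'}\in\mathcal H_{w(i')}$ for all $i'<i$, then $u(i')=w(i')$ for $i'<i$, and $u(i)$ is the largest index of a basis vector occurring in $f_i$. Therefore $z_1,\dots,z_r$ vanish exactly when
$$(u(1),\dots,u(i))\le(w(1),\dots,w(i-1),j)$$
lexicographically. For $r=d$ the condition is $u\le w$ lexicographically. For several $\sigma$, use the lexicographic order on concatenated permutations.

Let $\Omega_r\subset W$ be the resulting initial segment, with $\Omega_0=W$. It is a Bruhat lower set, since the lexicographic order refines the Bruhat order. By (2.1) and (3.1),
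$$Q/Q_{W\setminus\Omega_r}\ \text{ and }\ Q/Q_{\Omega_r}\ \text{ are $S$-free.}\tag{6.1}$$

**Induction.** Put $Q_r=Q\otimes_RR_r$. Over $\mathrm{Frac}\,S$ it is the sum of the components of $Q$ indexed by $\Omega_r$. We prove by induction that $Q_r\cong Q_{\Omega_r}$ as $C$-modules, and that $(z_{r+1},c_{r+1})$ is an exact pair on $Q_r$.

Assume the isomorphism for $r$. Write $N=Q_r$, $z=z_{r+1}$ and $c=c_{r+1}$. As $N$ is torsion-free, it equals $Q/Q_{W\setminus\Omega_r}$.

By Proposition 6.1 and Lemma 2.1, tensoring with $Q_{\mathfrak q}$ preserves short exact sequences of MCM modules, for every $\mathfrak q$ as in that proposition. So $(z,c)$ is an exact pair on $N_{\mathfrak p}$ for all $\mathfrak p$ of height at most one. The generic case gives
$$\ker z=N_{\Omega_{r+1}},\qquad\ker c=N_{W\setminus\Omega_{r+1}}.$$
Hence
$$N/\ker c=Q/Q_{W\setminus\Omega_{r+1}},\qquad N/\ker z\cong Q_{\Omega_r}/Q_{\Omega_{r+1}} .$$
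By (6.1), these two quotients and both kernels are $S$-free. Principle (D) now shows that
$$z:N/\ker z\to\ker c,\qquad c:N/\ker c\to\ker z$$
are isomorphisms. So $(z,c)$ is an exact pair on $N$, and $Q_{r+1}=N/\ker c\cong\ker z\cong Q_{\Omega_{r+1}}$. This completes the induction.

The periodic resolutions defined by these exact pairs give $Q_r\otimes^L_{R_r}R_{r+1}=Q_{r+1}$. Hence $Q\otimes^L_RR_d=Q_d$. As $R_d$ is regular, $Q\otimes_R^Lk(\xi)$ is bounded. Lemma 2.1 finishes the proof. ∎

## 7. The functor $\mathcal B$

For projective $M\in\mathcal O$, define
$$N_M=\mathrm{Hom}(M,P)=\mathrm{Hom}_C(\mathbb VM,C),\qquad\mathcal B(M)=\mathrm{Hom}_C(N_M,\mathcal O_X).$$
Extend $\mathcal B$ right exactly to $\mathcal O$, and let $L\mathcal B$ be its left derived functor.

For a simple reflection $s=(j\ \,j{+}1)$, let $\pi_s:X\to X^s$ forget $\mathcal H_j$. Locally it is a Tor-independent base change of the Grothendieck–Springer map for $\mathfrak{gl}_2$. So it is proper, has finite Tor-dimension and has trivial relative dualizing complex. Each fibre is finite or is the whole line of choices of $\mathcal H_j$. Also $R\pi_{s*}\mathcal O_X=C\otimes_{C^s}\mathcal O_{X^s}$. Put $\Psi_s=L\pi_s^*R\pi_{s*}$. It commutes with $R\mathcal Hom(-,\mathcal O_X)$.

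**Lemma 7.1.** *For projective $M$, the sheaf $\mathcal B(M)$ is MCM, and $\mathcal B(\Theta_sM)\cong\Psi_s\mathcal B(M)$ naturally in $M$.*

*Proof.* Bezrukavnikov and Riche [BR, §2] prove the convolution formula $\mathcal O_{X_s}\star\mathcal O_{X_w}\cong\mathcal O_{X_{sw}}$ for $sw>w$. The functor $\Psi_s$ is convolution with $\mathcal O_{X_e\cup X_s}$, which is an extension of $\mathcal O_{X_s}$ by $\mathcal O_{X_e}$. So for $sw>w$, the object $\Psi_s\mathcal O_{X_w}$ is an extension of $\mathcal O_{X_{sw}}$ by $\mathcal O_{X_w}$.

The map $\pi_s$ sends the smooth variety $X_s$ birationally onto the smooth variety $\pi_s(X_e)\cong X_e$. Hence $\Psi_s\mathcal O_{X_s}\cong\Psi_s\mathcal O_{X_e}$, and so $\Psi_s\mathcal O_{X_{sw}}\cong\Psi_s\mathcal O_{X_w}$.

By duality, $\Psi_s$ preserves the class $\mathcal K$ of summands of sheaves filtered by the $\mathcal O_{X_w}^\vee$. These sheaves are MCM. For $\mathcal G\in\mathcal K$ it follows that $R^1\pi_{s*}\mathcal G=0$ and $\Psi_s\mathcal G=\pi_s^*\pi_{s*}\mathcal G$.

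We have $\mathcal B(\Delta_{w_0})=\mathcal O_{X_{w_0}}^\vee\in\mathcal K$. Suppose $\mathcal B(M)\in\mathcal K$. Since $C\cong\mathrm{Hom}_{C^s}(C,C^s)$, we have $\pi_{s*}\mathcal B(M)=\mathrm{Hom}_{C^s}(N_M,\mathcal O_{X^s})$, and (O3) gives $N_{\Theta_sM}=C\otimes_{C^s}N_M$. We obtain a natural map
$$\Psi_s\mathcal B(M)=\pi_s^*\mathrm{Hom}_{C^s}(N_M,\mathcal O_{X^s})\longrightarrow\mathrm{Hom}_{C^s}(N_M,\mathcal O_X)=\mathcal B(\Theta_sM).$$
Both sides are reflexive, so it suffices to check that this is an isomorphism at points of codimension at most one. These lie above primes of $S$ of height at most one.

* If $b_j\ne b_{j+1}$ at the point, then $\pi_s$ is étale there.
* If $b_j=b_{j+1}$, then the local ring of $C^s$ is a discrete valuation ring, and $N_M$ is free over it.

In both cases the map is an isomorphism. We conclude by (O1). ∎

**Lemma 7.2.** *$\mathcal B(L_{w_0})$ is a line bundle on the subscheme $\{\nu=0\}$ of $X$.*

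*Proof.* Let $\mathcal N$ be the class of coherent sheaves killed by every $R\pi_{s*}$. The fibres of $\pi_s$ have dimension at most one, so $\mathcal N$ is closed under images of morphisms. Since $\Theta_sL_{w_0}=0$, Lemma 7.1 gives $R\pi_{s*}L\mathcal B(L_{w_0})=0$. By the same bound on fibres, $\mathcal L=\mathcal B(L_{w_0})$ lies in $\mathcal N$.

Suppose the support of $\mathcal G\in\mathcal N$ meets a fibre of $\pi_s$. The intersection cannot be finite, since $\pi_{s*}\mathcal G=0$. So it is the whole line. Any two flags are joined by a chain of such lines. Hence a nonzero member of $\mathcal N$ is nonzero on the open set $U_{w_0}$.

On $U_{w_0}$, (O3) identifies $\mathcal B(M)$ with $\mathrm{Hom}(\Delta_{w_0},M)\otimes_S\mathcal O_{U_{w_0}}$. So $\mathcal L$ restricts to $\mathcal O_{U_{w_0}}/\mathfrak m$, the structure sheaf of $\{\nu=0\}$ there. The image of a matrix entry of $\nu$ acting on $\mathcal L$ lies in $\mathcal N$ and vanishes on $U_{w_0}$, so it is zero.

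Thus $\mathcal L$ is a sheaf on $\{\nu=0\}$, a product of flag varieties, where each $\pi_s$ is a $\mathbb P^1$-bundle. As $R\pi_{s*}\mathcal L=0$, the sheaf $\mathcal L$ is a pullback along $\pi_s$ twisted by $\mathcal O(-1)$. Its fibre dimension is therefore constant along all the lines, and so equals one everywhere. ∎

**Lemma 7.3.** *The support of $L\mathcal B(L_w)$ contains every point $(0,\mathcal F,\mathcal H)$ of position at most $w$.*

*Proof.* Let $\eta$ be the generic point of the special fibre of $U_w$. Its closure contains all the stated points, and $a$ is a system of parameters at $\eta$. For $M$ of finite length, let $\chi_\eta(M)$ be the Euler characteristic of $L\mathcal B(M)_\eta$.

The complex $L\mathcal B(\Delta_u)$ has generic rank one on $X_u$ and zero on the other components. So $\chi_\eta(\Delta_u/\mathfrak m)$ is the multiplicity of $\mathcal O_{X_u,\eta}$ with respect to $a$. This is positive for $u=w$ and zero for $u<w$.

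In the Grothendieck group, $[L_w]$ is $[\Delta_w/\mathfrak m]$ plus a combination of the $[\Delta_u/\mathfrak m]$ with $u<w$. Hence $\chi_\eta(L_w)>0$, and $\eta$ lies in the support. ∎

## 8. Proofs of the main theorems

**Proof of Theorem B.** Finite flat dimension is Theorem 6.2. By Lemma 2.1, $Q\otimes\mathcal G$ is $S$-free for every MCM sheaf $\mathcal G$. Together with (2.2), this gives
$$\mathcal M(\nabla_w)=Q/Q_{W\setminus\{w\}}=Q\otimes\mathcal O_{X_w},$$
$$\mathcal M(\Delta_w)=Q_{\{w\}}=\mathrm{Hom}_R(\mathcal O_{X_w},Q)=Q\otimes\mathcal O_{X_w}^\vee.\tag{8.1}$$

Let $M$ be projective. The natural map $M\to\mathrm{Hom}_C(N_M,P)$ is an isomorphism. Indeed, for projective $M'$, (O3) and Gorenstein duality give $\mathrm{Hom}(M',M)=\mathrm{Hom}_C(N_M,N_{M'})$. By exactness, $\mathcal M(M)=\mathrm{Hom}_C(N_M,Q)$. Consider the natural map
$$Q\otimes_R\mathrm{Hom}_C(N_M,R)\longrightarrow\mathrm{Hom}_C(N_M,Q).$$
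Both sides are $S$-free, by Lemma 7.1 and (3.1).

Above a prime of height at most one, each local ring of $C$ is regular or is a node. Locally, $N_M$ is therefore a sum of copies of $C$ and of components $S_w$. For $C$ the map is clearly an isomorphism, and for $S_w$ it is (8.1). By (D), the map is an isomorphism.

Right exactness extends this isomorphism to all of $\mathcal O$. The formula for $\mathcal M(L_{w_0})$ now follows from Lemma 7.2. ∎

**Proof of Theorem A.** Put $q=\dim Q/\mathfrak m_AQ$, which is positive.

(1) By Theorem B and (3.2), $\dim S^{\rm cl}$ equals $q$ if $\nu$ vanishes at $\xi$, and equals $0$ otherwise. The operator $\nu$ vanishes at $\xi$ exactly when $\rho$ is de Rham.

(4) By Theorem B and (3.2), $\dim S_w^\dagger=q\cdot\dim(\omega_{X_w}\otimes k(\xi))$, whether or not $\rho$ is de Rham. In the de Rham case $q=\dim S^{\rm cl}$.

(2) The same formula shows that $x_w\in\mathcal E$ if and only if $\xi\in X_w$. This holds for $w=w_x$, and it forces $w\ge w_x$. If $w\ge w_x$, then $\Delta_{w_x}/\mathfrak m$ embeds in $\Delta_w/\mathfrak m$ by Verma's theorem. So $x_w\in\mathcal E$, by exactness of $\mathcal M$.

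(3) By (3.3), we must decide when $\mathcal M(L_w)\ne0$. If it is nonzero, then $x_w\in\mathcal E$, so $w\ge w_x$. Conversely, Theorem B and Lemmas 2.1 and 7.1, applied to a projective resolution, give
$$\mathcal M(L_w)\cong Q\otimes^L_RL\mathcal B(L_w)_\xi .$$
If $\rho$ is de Rham and $w\ge w_x$, then $L\mathcal B(L_w)_\xi\ne0$ by Lemma 7.3. Nakayama's lemma, applied to its top cohomology, gives $\mathcal M(L_w)\ne0$. ∎

## References

* [BC] J. Bellaïche, G. Chenevier, *Families of Galois representations and Selmer groups*, Astérisque 324 (2009).
* [BD] C. Breuil, Y. Ding, *Bernstein eigenvarieties*, arXiv:2109.06696.
* [BE] C. Breuil, M. Emerton, *Représentations p-adiques ordinaires de GL₂(ℚₚ) et compatibilité local-global*, Astérisque 331 (2010).
* [Be] R. Bezrukavnikov, *On two geometric realizations of an affine Hecke algebra*, Publ. Math. IHÉS 123 (2016).
* [BHS1] C. Breuil, E. Hellmann, B. Schraen, *Smoothness and classicality on eigenvarieties*, Invent. Math. 209 (2017).
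* [BHS2] C. Breuil, E. Hellmann, B. Schraen, *A local model for the trianguline variety and applications*, Publ. Math. IHÉS 130 (2019).
* [BP] G. Boxer, V. Pilloni, *Higher Coleman theory*, arXiv:2110.10251.
* [BPS] S. Bijakowski, V. Pilloni, B. Stroh, *Classicité de formes modulaires surconvergentes*, Ann. of Math. 183 (2016).
* [BR] R. Bezrukavnikov, S. Riche, *Affine braid group actions on derived categories of Springer resolutions*, Ann. Sci. ÉNS 45 (2012).
* [Br] C. Breuil, *Vers le socle localement analytique pour GLₙ II*, Math. Ann. 361 (2015).
* [Ca] A. Caraiani, *Monodromy and local-global compatibility for l = p*, Algebra Number Theory 8 (2014).
* [Ch1] G. Chenevier, *Une correspondance de Jacquet–Langlands p-adique*, Duke Math. J. 126 (2005).
* [Ch2] G. Chenevier, *On the infinite fern of Galois representations of unitary type*, Ann. Sci. ÉNS 44 (2011).
* [Di] Y. Ding, *Companion points and locally analytic socle for GL₂(L)*, arXiv:1602.08859.
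* [DPS] G. Dospinescu, V. Paškūnas, B. Schraen, *Infinitesimal characters in arithmetic families of Galois representations*, arXiv:2012.01041.
* [EGH] M. Emerton, T. Gee, E. Hellmann, *An introduction to the categorical p-adic Langlands program*, arXiv:2210.01404.
* [Fi] P. Fiebig, *The combinatorics of category O over symmetrizable Kac–Moody algebras*, arXiv:math/0305378.
* [Fo] J.-M. Fontaine, *Arithmétique des représentations galoisiennes p-adiques*, Astérisque 295 (2004).
* [He] Y. He, *Companion points and locally analytic socle conjecture for Steinberg case*, arXiv:2401.13242.
* [HHS] E. Hellmann, V. Hernandez, B. Schraen, *Patching and multiplicities of p-adic eigenforms*, arXiv:2406.01129.
* [Ji] Y. Jiang, *Classicality for Hilbert modular forms*, arXiv:2605.18426.
* [Jo] C. Johansson, *A trace formula approach to control theorems for overconvergent automorphic forms*, arXiv preprint (2013).
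* [Ki] M. Kisin, *Overconvergent modular forms and the Fontaine–Mazur conjecture*, Invent. Math. 153 (2003).
* [KPX] K. Kedlaya, J. Pottharst, L. Xiao, *Cohomology of arithmetic families of (φ,Γ)-modules*, J. Amer. Math. Soc. 27 (2014).
* [Pa1] L. Pan, *A note on some p-adic analytic Hecke actions*, arXiv preprint (2020).
* [Pa2] L. Pan, *On locally analytic vectors of the completed cohomology of modular curves II*, arXiv preprint (2022).
* [So] W. Soergel, *Kategorie O, perverse Garben und Moduln über den Koinvarianten zur Weylgruppe*, J. Amer. Math. Soc. 3 (1990); *The combinatorics of Harish-Chandra bimodules*, J. reine angew. Math. 429 (1992).
* [Wu] Z. Wu, *Local models for the trianguline variety and partially classical families*, arXiv:2103.03823; *Companion points on the eigenvariety with non-regular weights*, arXiv:2108.13879.
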